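\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,framed}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\size}{\operatorname{size}}
\newcommand{\PCSP}{\operatorname{PCSP}}

\title{Exact Pseudo-Expectations in Polynomial Time:\\ Blending SDPs with Integer Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Constant-degree sum-of-squares (SoS) is widely used as a polynomial-time algorithm. O'Donnell pointed out in 2017 that the usual justification has a gap: a low-degree proof may need coefficients with exponentially many bits. This is now known to happen even over Boolean variables, and polynomial running time has been established only under additional hypotheses on the constraints or the proofs.

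\smallskip
We remove these hypotheses. Given any polynomial system over $n$ Boolean variables, our algorithm runs in time polynomial in $n^d$ and the input size. It returns either a rational degree-$d$ pseudo-expectation that satisfies the system \emph{exactly}, or a checkable proof that the system has no solution. Thus SoS is weakly automatable by degree, with no bound on coefficients. It follows that SoS has feasible interpolation with respect to monomial size, and that every promise CSP decided by an exact semidefinite relaxation is in $\mathsf P$. We also show that, at every fixed degree, deciding whether a pseudo-expectation \emph{exists} is equivalent to general semidefinite feasibility.

\smallskip
The algorithm resembles the blend of convex programming and ring equations that Brakensiek and Guruswami used to solve linear programs over $\Z[\sqrt2]$. Their method starts from the affine hull of the feasible region, which is out of reach for a semidefinite program. We replace the hull by integer equations, found by Diophantine approximation, that only the true solutions are required to obey.
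\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The sum-of-squares hierarchy~\cite{Par00,Las01} turns simple proofs into algorithms. One describes the object to be found by polynomial constraints, and then computes a \emph{pseudo-expectation}: a linear functional that cannot be distinguished, by low-degree reasoning, from an average over true solutions. Any inequality with a low-degree SoS proof holds for this functional, and such inequalities drive the analysis of a rounding procedure. The same relaxations are used to refute unsatisfiable systems and to decide promise constraint satisfaction problems~\cite{BGS23,CZ23}.

This method needs an efficient way to compute the pseudo-expectation. At degree $d$, the task is a semidefinite program (SDP) of size $n^{O(d)}$. However, SDPs are only known to be solvable approximately, and a proof with huge coefficients says nothing about an approximate solution.

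\subsection{Sum-of-Squares and Bit Complexity}

O'Donnell~\cite{OD17} drew attention to this problem, showed that low-degree proofs can require exponentially many bits, and asked what happens over Boolean variables. Raghavendra and Weitz~\cite{RW17} found a Boolean example, and Hakoniemi~\cite{Hak21} found one for refutations. So no efficient algorithm can always print the SoS proof.

Positive results have come from restricting the system. Raghavendra and Weitz bound the coefficients when the solution set is sufficiently rich. Mastrolilli~\cite{Mas21} and Bulatov and Rafiey~\cite{BR22} study a related ideal membership problem for particular constraint languages. Further sufficient conditions are due to Gribling, Polak and Slot~\cite{GPS23} and to Bortolotti, Mastrolilli and Vargas~\cite{BMV25}.

The lower bounds leave open the question on which the applications depend: \emph{is there a polynomial-time algorithm that achieves everything constant-degree SoS promises?} Such an algorithm should find an exact pseudo-expectation whenever the system is satisfiable. It should also reject whenever the system has a low-degree refutation, although it need not print that refutation. The second requirement is the degree version of \emph{weak automatability}~\cite{AB04}. To our knowledge, neither was known to be achievable for general Boolean systems, even at degree two.

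\subsection{Our results}

We answer this question affirmatively. The algorithm repeats three steps.
\begin{enumerate}
\item Search for an exact solution of the SDP inside the current affine subspace.
\item If the search fails, find a polynomial $u$ with integer coefficients for which $|u|\le 1/2$ has a short SoS proof.
\item Conclude that $u=0$ on every Boolean solution, and add this equation to the subspace.
\end{enumerate}
We call a refutation that may use the inference in Step~3 a \emph{rounded refutation} (Definition~\ref{df:rounded}). It can be checked in polynomial time.

\begin{thm}\label{thm:main}
There is a deterministic algorithm with the following behavior. Its input is an even integer $d\ge2$ and a system $\Phi$ of rational polynomial equations and inequalities of degree at most $d$ in $n$ Boolean variables. In time $((n+1)^d+\size(\Phi))^{O(1)}$, it outputs either
\begin{enumerate}
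\item[(a)] a rational degree-$d$ pseudo-expectation satisfying $\Phi$ exactly, or
\item[(b)] a degree-$d$ rounded refutation of $\Phi$.
\end{enumerate}
It outputs (a) if $\Phi$ is satisfiable. It outputs (b) if $\Phi$ has a degree-$d$ SoS refutation with arbitrary real coefficients.
\end{thm}

For a minimization problem, this gives a number lying between the SoS value and the true optimum, with no additive error (Corollary~\ref{cor:opt}). It also removes the dependence on coefficients from Hakoniemi's feasible interpolation theorem~\cite{Hak20} (Corollary~\ref{cor:interp}). The method extends to real variables whenever there is a rational solution of moderate bit length (Theorem~\ref{thm:rational}).

\smallskip\noindent\textbf{Promise CSPs.} The power of SDP relaxations for promise CSPs is characterized in terms of their \emph{exact} feasibility~\cite{BGS23,CZ23}. Such a characterization does not by itself put a problem in $\mathsf P$. We close this gap, also for relaxations that combine an SDP with integer equations, in the style of~\cite{BGWZ20,CZ24}.

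\begin{thm}[Informal version of Theorem~\ref{thm:pcsp}]
A promise CSP that is decided by an exact semidefinite relaxation of polynomial size, alone or refined by integer equations, is in $\mathsf P$.
\end{thm}

\noindent\textbf{The Remaining Case.} A system may be unsatisfiable and still have a pseudo-expectation. In that case Theorem~\ref{thm:main} allows either output. In particular, we do not decide feasibility of the SDP or compute its value. Deciding feasibility would resolve a much more general open problem.

\begin{thm}\label{thm:hard}
For each fixed even $d\ge2$, deciding whether a system of quadratic constraints over Boolean variables has a degree-$d$ pseudo-expectation is polynomial-time equivalent to semidefinite feasibility.
\end{thm}

\noindent\textbf{Sources of the Method.} The density argument in Theorem~\ref{thm:ring} comes from Brakensiek and Guruswami~\cite{BG19}. To solve a linear program over a dense ring, they compute the affine hull of the feasible region, solve its equations over the ring, and then move within the hull to a ring point near the relative interior. (See also the later work on dyadic linear programming~\cite{ACGT}.) They use this inside a \emph{sandwich}, a tractable problem lying between the two sides of a promise. We also work under a promise, but use it to avoid computing the hull. Corollary~\ref{cor:blend} is the resulting version of their theorem for general convex sets.

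The loop that finds our equations is classical, and we do not claim it as new. Gr\"otschel, Lov\'asz and Schrijver~\cite{GLS88} alternate the ellipsoid method with simultaneous Diophantine approximation to handle polyhedra that are not full-dimensional. Related dimension reductions appear in Lenstra's algorithm~\cite{Len83} and in work of Jiang~\cite{Jia22}. Running the ellipsoid method until it either finds a usable point or excludes all integer solutions is known as round-or-cut~\cite{CFLP00}. Our contribution is to apply the loop to the non-polyhedral set of pseudo-expectations, to extract proofs and ring-valued solutions from it, and to derive the results above.

\subsection{Overview of ideas for a special case}

The following example is a simple variant of the repeated-squaring systems in~\cite{OD17,RW17,Hak21}. Let $n\ge2$, take Boolean variables $x_i,x_i'$ for $1\le i\le n$, and put $u_i=x_i-x_i'$. The constraints are
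\[
-u_1\ge0,\qquad u_i-u_{i+1}^2\ge0\quad(1\le i<n),\qquad u_n-\tfrac12\ge0 .
\]
The identity
\[
2\epsilon(\epsilon-u_{i+1})=(\epsilon-u_{i+1})^2+(u_i-u_{i+1}^2)+(\epsilon^2-u_i)
\]
shows inductively that $u_i\le\epsilon$ has a degree-$2$ proof for every $\epsilon>0$. Hence the system has a degree-$2$ refutation.

\textbf{Why approximation fails.} Let $t_i=2^{-2^{n-i}}$. Make different pairs uncorrelated, and set
\[
\pE x_i=\frac{1+t_i}{2},\qquad \pE x_i'=\frac{1-t_i}{2},\qquad \pE x_ix_i'=\frac{1-t_i^2}{2}.
\]
All four entries in the covariance matrix of a pair equal $(1-t_i^2)/4$, so $\pE$ is nonnegative on squares of linear polynomials. Moreover $\pE u_i=t_i$ and $\pE u_i^2=t_i^2$. Thus $\pE$ violates only the first constraint, and only by $2^{-2^{n-1}}$. An SDP solver working to polynomially many bits may accept it.

\textbf{Why integrality helps.} The constraints give $u_2^2\le u_1\le0$, so $|u_1|\le1/2$. Since $u_1$ is an integer on Boolean points, we may add the equation $u_1=0$. Once $u_i=0$ is available, the identities
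\[
\tfrac12\pm u_{i+1}=\tfrac14+\left(\tfrac12\pm u_{i+1}\right)^2+(u_i-u_{i+1}^2)-u_i
\]
let us add $u_{i+1}=0$. After $n$ steps we contradict the last constraint. The coefficients stay small because each step discards the accumulated error.

In general, nobody tells us the polynomials $u_i$. However, when the ellipsoid method fails to find a solution, it confines all solutions to a very thin slab. We approximate the normal of this slab by an integer vector. The two sides of the resulting inequality $|u|\le1/2$ then have short proofs by linear programming duality.

\subsection{Organization}

Section~\ref{sec:prelim} gives definitions and the classical tools. Section~\ref{sec:convex} presents the algorithm for an arbitrary convex set. Section~\ref{sec:sos} applies it to SoS, and Section~\ref{sec:pcsp} to promise CSPs. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. Section~\ref{sec:conclusion} lists open questions.

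\section{Preliminaries}\label{sec:prelim}

\subsection{Proofs and Pseudo-Expectations}

Except in Section~\ref{subsec:rational}, variables are Boolean, and polynomials are kept multilinear using $x_i^2=x_i$. A \emph{system} $\Phi$ consists of inequalities $g_j\ge0$ and equations $h_l=0$ with rational coefficients written in binary. We always include $g_0=1$.

To treat degree and monomial size together, we record which monomials a proof may use.

\begin{df}
A \emph{format} $\cM$ lists a set $M_j$ of monomials for each $g_j$, with $1\in M_0$, and a set $M_l'$ for each $h_l$. An \emph{$\cM$-combination} is a polynomial
\[
\sum_j g_j\sum_i\lambda_{ji}\,q_{ji}^2+\sum_l p_lh_l ,
\]
where $\lambda_{ji}\ge0$, each $q_{ji}$ is a real polynomial supported on $M_j$, and each $p_l$ is a real polynomial supported on $M_l'$. An \emph{$\cM$-refutation} expresses $-1$ as an $\cM$-combination.
\end{df}

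In the \emph{degree-$d$ format}, $M_j$ contains all monomials of degree at most $(d-\deg g_j)/2$, and $M_l'$ contains all monomials of degree at most $d-\deg h_l$.

Let $\cN$ be the set of non-constant monomials that occur in the products $g_jmm'$ with $m,m'\in M_j$, or in the products $h_lm$ with $m\in M_l'$. Its size is polynomial in the sizes of $\Phi$ and $\cM$.

\begin{df}
An \emph{$\cM$-pseudo-expectation} is a linear functional $\pE$ on the span of $\{1\}\cup\cN$ such that $\pE1=1$ and $\pE f\ge0$ for every $\cM$-combination $f$.
\end{df}

Equivalently, $\pE1=1$, every matrix $(\pE[g_jmm'])_{m,m'\in M_j}$ is positive semidefinite, and $\pE[h_lm]=0$ for all $m\in M_l'$. Evaluation at a solution is a pseudo-expectation. A system with an $\cM$-refutation has no $\cM$-pseudo-expectation.

\begin{df}\label{df:rounded}
A \emph{rounded $\cM$-refutation} consists of polynomials $u_1,\dots,u_t$ with integer coefficients, together with the following identities over $\Q$.
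\begin{enumerate}
\item For each $i$, both $\frac12+u_i$ and $\frac12-u_i$ are written as the sum of an $\cM$-combination, a nonnegative combination of the polynomials $1\pm m$ for $m\in\cN$, and a linear combination of $u_1,\dots,u_{i-1}$.
\item The constant $-1$ is written in the same way, using all of $u_1,\dots,u_t$.
\end{enumerate}
\end{df}

Such a refutation is sound. At a Boolean solution, induction shows that each $u_i$ is an integer of absolute value at most $1/2$, hence zero. The last identity then gives $-1\ge0$.

In the degree-$d$ format with $d$ even, the polynomials $1\pm m$ are already $\cM$-combinations. Indeed, write $m=m_1m_2$ with both factors of degree at most $d/2$. Then
\begin{equation}\label{eq:box}
2(1\pm m)=(m_1\pm m_2)^2+(1-m_1)^2+(1-m_2)^2 .
\end{equation}

\subsection{Classical Tools}

We use the ellipsoid method in the following form. (In dimension one it is bisection.)

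\begin{fact}[{\cite[Theorem 3.2.1]{GLS88}}]\label{fact:ell}
There is an oracle-polynomial-time algorithm with the following property. It is given $r\ge1$, a rational radius, and a rational $\epsilon>0$. It asks queries $(w,\delta)$ with $w\in\Q^r$ and rational $\delta>0$. Let $C\subseteq\R^r$ be a closed convex subset of the ball of the given radius about the origin. Suppose that each query is answered by a vector $c\in\Q^r$ with $\|c\|_\infty=1$ and
\[
c\cdot w'\le c\cdot w+\delta\qquad\text{for all }w'\in C .
\]
Then the algorithm outputs a rational positive definite matrix $A$ and a rational point $a$ such that the ellipsoid $E=\{w:(w-a)^TA^{-1}(w-a)\le1\}$ contains $C$ and has volume at most $\epsilon$.
\end{fact}

\begin{fact}[{\cite{LLL82}; see \cite[Section 5.3]{GLS88}}]\label{fact:lll}
Given $\alpha\in\Q^s$ and a rational $0<\rho<1$, one can find in polynomial time $q\in\Z$ and $p\in\Z^s$ such that $1\le q\le2^{s^2}\rho^{-s}$ and $\|q\alpha-p\|_\infty\le\rho$.
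\end{fact}

We also use three standard polynomial-time procedures~\cite{GLS88}. Rational linear programs can be solved together with their duals. Integer linear equations can be solved over $\Z$, or shown to have no integer solution. Finally, Gaussian elimination on a rational symmetric matrix $S$ either verifies $S\succeq0$ or finds a rational vector $q$ with $q^TSq<0$.

\section{Convex Programming with an Integrality Promise}\label{sec:convex}

Let $K\subseteq\R^N$ be closed and convex. A \emph{separation procedure} takes a rational point $y$ and either confirms $y\in K$ or returns a \emph{cut}. A cut is a rational affine function $\ell$ that is nonnegative on $K$ and has $\ell(y)<0$. We assume that the procedure runs in time polynomial in the sizes of $y$ and of the description of $K$. We assume nothing about the volume, affine hull, or extreme points of $K$.

\subsection{Certificates}

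For positive integers $R$ and $Q$, let
\[
Y(R,Q)=\{y\in[-R,R]^N: ky\in\Z^N\text{ for some integer }1\le k\le Q\}.
\]
These are the points that the algorithm must not lose.

\begin{df}\label{df:cert}
An \emph{emptiness certificate} consists of cuts, affine functions $u_1,\dots,u_t$ with integer coefficients, and the following rational identities. Each function $\frac1{2Q}\pm u_i$ is written as a nonnegative combination of $1$, the cuts, and the functions $R\pm y_j$, plus a linear combination of $u_1,\dots,u_{i-1}$. The constant $-1$ is written in the same way, using all of $u_1,\dots,u_t$.
\end{df}

A certificate proves that $K\cap Y(R,Q)=\emptyset$. To see this, suppose that $y$ lies in the intersection and has common denominator $k\le Q$. Inductively, $u_i(y)$ is a multiple of $1/k$ of absolute value at most $1/(2Q)$, so it vanishes. The last identity is then a contradiction.

\begin{thm}\label{thm:convex}
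In time polynomial in $N$, $\log R$, $\log Q$ and the description of $K$, one can find either a rational point of $K$ or an emptiness certificate with $t\le N$.
\end{thm}

\subsection{The algorithm and analysis}

Fix the parameters
\[
\rho=\frac1{4Q(NR+1)},\qquad T=2^{(N+1)^2}\rho^{-(N+1)},\qquad \eta=\frac1{4QT}.
\]
They have polynomial bit length, and they do not change between rounds.

\begin{framed}
\noindent Start with $H=\R^N$ and repeat the following round.
\begin{enumerate}
\item Let $r=\dim H$. Choose a set $J$ of $r$ coordinates such that the projection $H\to\R^J$ is a bijection. Let $\varphi$ be its inverse.
\item If $r=0$, test the single point of $H$. \textbf{Output} it if it lies in $K$. Otherwise record the cut and go to Step 4.
\item Run the ellipsoid method in $\R^J$ with radius $rR$ and $\epsilon=(\eta/r)^r$. On a query $(w,\delta)$, test $\varphi(w)$.
\begin{itemize}
\item If $\varphi(w)\in K$, \textbf{output} it.
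\item Otherwise record the cut $\ell$. If $\ell\circ\varphi$ is constant, go to Step 4. If not, answer with $-\nabla(\ell\circ\varphi)$, scaled to have maximum norm $1$.
\end{itemize}
\item Let $P$ be the set of points of $H\cap[-R,R]^N$ at which all recorded cuts are nonnegative. If $P=\emptyset$, \textbf{output} a certificate.
\item From the final ellipsoid, find $c\in\Q^J$ and $\gamma\in\Q$ such that $\|c\|_\infty=1$ and $|c\cdot y_J-\gamma|\le\eta$ on $P$.
\item Apply Fact~\ref{fact:lll} to $(c,\gamma)$ with precision $\rho$, obtaining $q$ and $(p,p_0)$. Set $u(y)=p\cdot y_J-p_0$, and replace $H$ by $H\cap\{u=0\}$.
\end{enumerate}
\centering\textbf{Algorithm 3.1.} Finding an exact point or an emptiness certificate.
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Any point that is output has passed an exact membership test. We check the other steps in order.

\emph{The ellipsoid contains the projection of $P$.} Suppose that $\ell$ is returned for the query $w$, and that $c$ is our answer. If $\ell(\varphi(w'))\ge0$, then $\ell(\varphi(w'))>\ell(\varphi(w))$, so $c\cdot w'<c\cdot w$. Thus all answers are valid for the set $\{w\in[-R,R]^J:\varphi(w)\in K\}$, and the run ends within the time bound of Fact~\ref{fact:ell}.

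If $r=0$, or if some $\ell\circ\varphi$ is constant, then a recorded cut is negative on all of $H$, and $P$ is empty. So Step 5 is reached only after a complete run. The answers in that run are also valid for
\[
C=\{w\in[-R,R]^J:\ \ell(\varphi(w))\ge0\text{ for every recorded cut }\ell\}.
\]
The ellipsoid method sees only the answers, so its guarantee applies to $C$ as well. Hence $y_J\in E$ for every $y\in P$.

\emph{Step 5 is possible.} Apply Gram--Schmidt orthogonalization, without normalizing, to the unit vectors under the inner product $(c,c')\mapsto c^TAc'$. This gives rational vectors $c_1,\dots,c_r$, each having an entry equal to $1$, with $\prod_i c_i^TAc_i=\det A$. Take one for which $c_i^TAc_i$ is smallest, and scale it down to a vector $c$ with $\|c\|_\infty=1$. Put $\gamma=c\cdot a$. For $w\in E$, the Cauchy--Schwarz inequality gives
\[
|c\cdot w-\gamma|\le(c^TAc)^{1/2}\le(\det A)^{1/(2r)} .
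\]
The unit ball in $\R^r$ has volume at least $r^{-r}$, so $r^{-r}(\det A)^{1/2}\le\epsilon$. The right-hand side above is therefore at most $r\epsilon^{1/r}=\eta$.

\emph{The new equation is justified.} We have $q\le T$. For $y\in P$,
\begin{equation}\label{eq:thin}
|u(y)|\le q\,|c\cdot y_J-\gamma|+\rho(rR+1)\le T\eta+\rho(NR+1)=\frac1{2Q}.
\end{equation}
The polytope $P$ is nonempty. It is defined by the recorded cuts, the functions $R\pm y_j$, and the earlier equations. By linear programming duality, \eqref{eq:thin} yields the two identities for $u$ required in Definition~\ref{df:cert}. When $P$ is empty in Step 4, Farkas' lemma yields the final identity. All these identities can be computed by linear programming.

\emph{The dimension drops.} Some entry $c_j$ is $\pm1$. Since $\rho<1$, the corresponding integer $p_j$ is $\pm q$, which is nonzero. The coordinates in $J$ vary freely on $H$, so $u$ is not constant on $H$. Thus the new $H$ is nonempty and has dimension $r-1$. There are at most $N$ equations and $N+1$ rounds.

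\emph{The numbers stay small.} We have $|p_j|\le T+1$. Since $P\ne\emptyset$, we have $|\gamma|\le NR+1$, and so $|p_0|\le T(NR+1)+1$. These bounds do not depend on the round. Hence $H$ is always given by at most $N$ equations of a fixed polynomial size. By Cramer's rule, $\varphi$ also has a fixed polynomial size. It follows that the queries, the cuts, and the linear programs have polynomial size in every round.
\end{proof}

\subsection{Solutions in dense rings}

We now take $Q=1$ and restrict the coordinates of the output. As in~\cite{BG19}, the point is that ring-valued vectors are dense in a rational affine subspace as soon as the subspace contains one of them.

\begin{thm}\label{thm:ring}
Fix an integer $b\ge2$. In polynomial time, one can either find a point of $K\cap\Z[1/b]^N$ or correctly report that $K$ has no integer point in $[-R,R]^N$.
\end{thm}

\begin{proof}
We make two changes to Algorithm 3.1.

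First, at the start of each round, find a point $z\in H\cap\Z^N$. Every integer point of $K\cap[-R,R]^N$ lies in $H$, so if $z$ does not exist we report that there is none. If $r=0$, the point tested in Step 2 is $z$.

Second, on a query $(w,\delta)$, write $\varphi(w)=z+v/k$ with $v\in\Z^N$ and $k$ a positive integer. Choose $\beta\in\Z[1/b]$ of polynomial size with $|\beta-1/k|\,\|v\|_1\le\delta$. Test $y=z+\beta v$ in place of $\varphi(w)$. This point lies in $H\cap\Z[1/b]^N$, and $\|y_J-w\|_1\le\delta$. Suppose that a cut $\ell$ is returned and that $c$ is our answer. Every $w'$ with $\ell(\varphi(w'))\ge0$ satisfies
\[
c\cdot w'<c\cdot y_J\le c\cdot w+\delta .
\]
So the answer is valid for Fact~\ref{fact:ell}. The rest of the analysis is unchanged.
\end{proof}

Two runs produce a convex solution and a compatible integer solution. Combining solutions for two primes is a device also used by Berkholz and Grohe~\cite{BeG17}.

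\begin{cor}\label{cor:blend}
In polynomial time, one can either correctly report that $K$ has no integer point in $[-R,R]^N$, or find all of the following:
\begin{enumerate}
\item a rational point $y\in K$;
\item a point $z\in\Z^N$ such that every affine function that is nonnegative on $K$ and vanishes at $y$ also vanishes at $z$;
\item a point of $K\cap\Z[\sqrt2]^N$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:ring} with $b=2$ and with $b=3$. If neither run reports emptiness, we obtain $y',y''\in K$ and an exponent $s$ such that $2^sy'$ and $3^sy''$ are integral. Choose integers $a',a''$ with $a'2^s+a''3^s=1$, and set
\[
y=\tfrac12(y'+y''),\qquad z=a'2^sy'+a''3^sy''.
\]
An affine function that is nonnegative on $K$ and zero at $y$ is zero at both $y'$ and $y''$. It is therefore zero at their affine combination $z$.

If $y'=y''$, then $z$ itself serves for the third item. Otherwise, put $v=6^s(y''-y')\in\Z^N$. The segment from $y'$ to $y''$ consists of the points $z+\beta v$, where $\beta$ ranges over an interval with distinct rational endpoints. An element of $\Z[\sqrt2]$ in this interval can be found in polynomial time~\cite[Section 4]{BG19}.
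\end{proof}

\section{Applications to Sum-of-Squares}\label{sec:sos}

\subsection{Boolean Systems}

We prove the main result for an arbitrary format.

\begin{thm}\label{thm:format}
Given a system $\Phi$ and a format $\cM$, one can find in polynomial time either a rational $\cM$-pseudo-expectation or a rounded $\cM$-refutation.
\end{thm}

\begin{proof}
Identify a functional satisfying $\pE1=1$ with the vector $y=(\pE m)_{m\in\cN}$. A polynomial $f$ in the span of $\{1\}\cup\cN$ then corresponds to the affine function $y\mapsto\pE f$. This correspondence is a linear bijection, and it preserves integrality of coefficients. Let $K$ be the closed convex set of $\cM$-pseudo-expectations.

We describe a separation procedure. If $\pE[h_lm]\ne0$ for some $m\in M_l'$, return whichever of $\pm h_lm$ has negative value. Otherwise test each matrix $(\pE[g_jmm'])_{m,m'\in M_j}$. If one is not positive semidefinite, we obtain a rational polynomial $q$ supported on $M_j$ with $\pE[g_jq^2]<0$, and we return $g_jq^2$. If all tests pass, then $y\in K$.

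Apply Theorem~\ref{thm:convex} with $R=Q=1$. A point of $K$ is the desired pseudo-expectation. Suppose instead that we receive an emptiness certificate. Read each of its affine functions as a polynomial. A nonnegative combination of $1$ and the cuts becomes an $\cM$-combination, and the functions $R\pm y_j$ become the polynomials $1\pm m$. The result is a rounded $\cM$-refutation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:format} to the degree-$d$ format. A satisfiable system has no rounded refutation, and a system with an SoS refutation has no pseudo-expectation.
\end{proof}

\subsection{Optimization and Interpolation}

\begin{cor}\label{cor:opt}
Let $\Phi$ and $d$ be as in Theorem~\ref{thm:main}, with $\Phi$ satisfiable. Let $f$ be an integer polynomial of degree at most $d$. In time polynomial in $(n+1)^d$ and the input size, one can find an integer $\theta$ and a rational degree-$d$ pseudo-expectation for $\Phi$ such that
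\[
\pE f\le\theta\le\min\{f(x):x\text{ satisfies }\Phi\}.
\]
\end{cor}

\begin{proof}
For an integer $\theta$, let $\Phi_\theta$ be $\Phi$ with the added constraint $\theta-f\ge0$. Let $F$ be the sum of the absolute values of the coefficients of $f$. The system $\Phi_F$ is satisfiable, so our algorithm returns a pseudo-expectation for it. By \eqref{eq:box}, every pseudo-expectation has $\pE f\ge-F$, so the algorithm refutes $\Phi_{-F-1}$.

Now bisect, keeping one refuted endpoint and one endpoint that has a pseudo-expectation. This does not require the answers to be monotone in $\theta$. We end with a pseudo-expectation for $\Phi_\theta$ and a refutation of $\Phi_{\theta-1}$. Since $f$ takes integer values, $f\ge\theta$ on every solution of $\Phi$.
\end{proof}

The \emph{monomial size} of an SoS refutation is the total number of monomials in its polynomials $q_{ji}$ and $p_l$. The next statement places no restriction on degree or coefficients.

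\begin{cor}\label{cor:interp}
Let $\Phi(x,z)$ and $\Psi(y,z)$ be systems that share only the variables $z$. Suppose that their union has an SoS refutation of monomial size $s$. Then there is a Boolean circuit of size $(s+\size(\Phi)+\size(\Psi))^{O(1)}$ that, given an assignment $a$ to $z$, names an unsatisfiable system among $\Phi(x,a)$ and $\Psi(y,a)$.
\end{cor}

\begin{proof}
Take the format consisting of the monomials used by the refutation, and delete the variables $y$ and $z$ from every monomial. Keep the resulting sets for the constraints of $\Phi$. Add to $M_0$ the resulting sets for the inequalities of $\Psi$. Call this format $\cM$, and hard-wire it into the circuit.

On input $a$, run Theorem~\ref{thm:format} on $\Phi(x,a)$ and $\cM$. If it finds a rounded refutation, name $\Phi(x,a)$. Otherwise name $\Psi(y,a)$.

To justify the second case, suppose that $b$ satisfies $\Psi(y,a)$. Substitute $y=b$ and $z=a$ in the original refutation. The equations of $\Psi$ vanish, and its inequalities become nonnegative constants. What remains is an $\cM$-refutation of $\Phi(x,a)$. This is impossible, because we found a pseudo-expectation.
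\end{proof}

\subsection{Extending to Real Variables}\label{subsec:rational}

In this subsection the variables are real, and polynomials are not reduced. Pseudo-expectations are defined as before. Boolean variables can still be included through the equations $x_i^2-x_i=0$.

\begin{thm}\label{thm:rational}
Let $\Phi$ have degree at most $d$ in $n$ real variables. Suppose that it has a rational solution whose numerators and denominators are at most $2^B$ in absolute value. Given $\Phi$, $d$ and $B$, one can find an exact rational degree-$d$ pseudo-expectation in time $((n+1)^d+\size(\Phi)+B)^{O(1)}$.
\end{thm}

\begin{proof}
At the given solution, every monomial of degree at most $d$ has absolute value at most $R=2^{Bd}$. These values have a common denominator of at most $Q=2^{Bnd}$. So the set $K$ of pseudo-expectations meets $Y(R,Q)$, and no emptiness certificate exists. Apply Theorem~\ref{thm:convex} with the separation procedure from Theorem~\ref{thm:format}.
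\end{proof}

\section{Applications to Promise CSPs}\label{sec:pcsp}

Let $\mathbf A$ and $\mathbf B$ be finite relational structures with a homomorphism $\mathbf A\to\mathbf B$. The problem $\PCSP(\mathbf A,\mathbf B)$ asks us to accept an instance $\mathbf X$ if $\mathbf X\to\mathbf A$, and to reject it if $\mathbf X\not\to\mathbf B$.

\begin{df}
A \emph{semidefinite relaxation} for $\mathbf A$ constructs from $\mathbf X$, in polynomial time, a set $K(\mathbf X)\subseteq\R^N$ defined by rational linear equations and linear matrix inequalities. We require that $K(\mathbf X)$ contain a point of $\{-1,0,1\}^N$ whenever $\mathbf X\to\mathbf A$. The relaxation \emph{accepts} if $K(\mathbf X)\ne\emptyset$.

Its \emph{affine refinement} accepts if there are $y\in K(\mathbf X)$ and $z\in\Z^N$ such that $z$ satisfies the linear equations, and $z_i=0$ for each coordinate $i$ that is nonnegative on $K(\mathbf X)$ and has $y_i=0$.
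\end{df}

Examples include the basic SDP and each fixed level of the SoS hierarchy, written in terms of inner products and local probabilities. We say that a test \emph{decides} $\PCSP(\mathbf A,\mathbf B)$ if it accepts every $\mathbf X\to\mathbf A$, and every instance it accepts maps to $\mathbf B$.

\begin{thm}\label{thm:pcsp}
If a semidefinite relaxation or its affine refinement decides $\PCSP(\mathbf A,\mathbf B)$, then $\PCSP(\mathbf A,\mathbf B)\in\mathsf P$.
\end{thm}

\begin{proof}
Gaussian elimination gives a separation procedure for $K(\mathbf X)$, as in Theorem~\ref{thm:format}. Apply Corollary~\ref{cor:blend} with $R=1$. If it reports that there is no integer point, then $\mathbf X\not\to\mathbf A$, and we reject. Otherwise we accept. In this case the points $y$ and $z$ from the corollary show that both the relaxation and its affine refinement accept, so $\mathbf X\to\mathbf B$.
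\end{proof}

\section{Deciding Existence of a Pseudo-Expectation}\label{sec:hard}

\emph{Semidefinite feasibility} asks, for symmetric integer matrices $F_0,\dots,F_k$, whether $F_0+\sum_it_iF_i\succeq0$ for some $t\in\R^k$. It is at least as hard as comparing numbers given by arithmetic circuits~\cite{TV08}. To prove Theorem~\ref{thm:hard}, we simulate real variables by sums of Boolean ones, an idea taken from~\cite{RW17,Hak21}. We need two known facts.

\begin{fact}[\cite{PK97}]\label{fact:pk}
A feasible instance has a solution with $\|t\|_\infty\le2^{2^L}$, where $L$ is a fixed polynomial in the size of the instance.
\end{fact}

\begin{fact}[\cite{Gri01}]\label{fact:knap}
Let $2e\le m$ be positive integers, and let $r$ be real with $e-1<r<m-e+1$. Define a linear functional on multilinear polynomials in $m$ variables by
\[
G_r\Big(\prod_{i\in S}x_i\Big)=\prod_{j=0}^{|S|-1}\frac{r-j}{m-j}.
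\]
Then $G_r(q^2)\ge0$ whenever $\deg q\le e$, and $G_r\big(p\cdot(\sum_ix_i-r)\big)=0$ whenever $\deg p<m$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For fixed $d$, existence of a pseudo-expectation is an instance of semidefinite feasibility of polynomial size. We give a reduction in the other direction.

Given $F_0,\dots,F_k$, take $L$ from Fact~\ref{fact:pk}. Choose a positive integer $C$ such that $C^2$ is at least the sum of the absolute values of all entries of all the $F_i$. Consider the following system in unknowns $s_0,\dots,s_L$, unknowns $t_1,\dots,t_k$, and a square matrix $V$ of unknowns:
\begin{equation}\label{eq:real}
s_0\ge\tfrac12,\qquad s_{j+1}\ge s_j^2\quad(0\le j<L),\qquad s_LF_0+\sum_{i=1}^kt_iF_i=C^2VV^T .
\end{equation}
Give each unknown $\xi$ its own block of $4d$ Boolean variables, and replace $\xi$ by
\[
\ell_\xi=x_{\xi,1}+\dots+x_{\xi,4d}-2d .
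\]
This produces a quadratic Boolean system $\Phi$.

Suppose that $\Phi$ has a degree-$d$ pseudo-expectation. We keep the names of the unknowns for the corresponding linear polynomials. Then $\pE s_0>0$ and $\pE s_{j+1}\ge\pE s_j^2\ge(\pE s_j)^2$, so $\pE s_L>0$. Also $\pE[VV^T]\succeq0$, because $w^TVV^Tw$ is a sum of squares of linear polynomials for every real vector $w$. Hence the numbers $\pE t_i/\pE s_L$ solve the semidefinite program.

Conversely, suppose that the program is feasible, and take a solution $t^*$ as in Fact~\ref{fact:pk}. Set $s_j=2^{-2^j}$ and $t_i=s_Lt_i^*$. These numbers lie in $[-1,1]$. The matrix $s_LF_0+\sum_it_iF_i$ is positive semidefinite, and its diagonal entries are at most $C^2$. It therefore equals $C^2VV^T$ for some $V$ with entries in $[-1,1]$. Thus \eqref{eq:real} has a real solution $\tau$ with every coordinate in $[-1,1]$.

On the block of $\xi$, use the functional $G_{2d+\tau_\xi}$ with $m=4d$ and $e=d$. Let $\pE$ be the tensor product of these functionals. A tensor product of positive semidefinite forms is positive semidefinite, so $\pE q^2\ge0$ whenever $\deg q\le d$. Moreover, $\pE[p\cdot(\ell_\xi-\tau_\xi)]=0$ whenever $\deg p<4d$. It follows that
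\[
\pE[p\cdot f(\ell)]=f(\tau)\,\pE p\qquad\text{whenever }\deg p\le d\text{ and }\deg f\le2 .
\]
Since $\tau$ satisfies \eqref{eq:real}, the functional $\pE$ is a degree-$d$ pseudo-expectation for $\Phi$.
\end{proof}

\section{Conclusions}\label{sec:conclusion}

For Boolean systems, three tasks associated with constant-degree SoS have different complexities. Printing a refutation can take exponential time~\cite{Hak21}. Deciding whether a pseudo-expectation exists is equivalent to semidefinite feasibility. Finding an exact pseudo-expectation for a satisfiable system, which is the task that rounding algorithms need, takes polynomial time.

Our argument depends on the presence of a rational solution of small bit length. It does not cover real systems whose only solutions are irrational, and it would be interesting to know what can be recovered there.

A second question concerns the rounding inference. Suppose that a degree-$d$ refutation exists. Can one efficiently find an ordinary SoS refutation of degree $O(d)$ whose coefficients are represented by arithmetic circuits?

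Finally, Theorem~\ref{thm:pcsp} concerns decision problems. Larrauri~\cite{Lar25} showed that rounding even linear relaxations of promise CSPs can be hard. Corollary~\ref{cor:blend} supplies exact semidefinite solutions over $\Z[\sqrt2]$, and we leave open which promise CSPs admit an efficient rounding of them.

\begin{thebibliography}{BGWZ20}
\small
\bibitem[AB04]{AB04} A.~Atserias and M.~L.~Bonet. On the automatizability of resolution and related propositional proof systems. \emph{Information and Computation} 189, 2004.
\bibitem[ACGT23]{ACGT} A.~Abdi, G.~Cornu\'ejols, B.~Guenin, and L.~Tun\c{c}el. Dyadic linear programming and extensions. Preprint, 2023.
\bibitem[BeG17]{BeG17} C.~Berkholz and M.~Grohe. Linear Diophantine equations, group CSPs, and graph isomorphism. \emph{SODA}, 2017.
\bibitem[BG19]{BG19} J.~Brakensiek and V.~Guruswami. An algorithmic blend of LPs and ring equations for promise CSPs. \emph{SODA}, 2019. arXiv:1807.05194.
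\bibitem[BGS23]{BGS23} J.~Brakensiek, V.~Guruswami, and S.~Sandeep. SDPs and robust satisfiability of promise CSP. \emph{STOC}, 2023.
\bibitem[BGWZ20]{BGWZ20} J.~Brakensiek, V.~Guruswami, M.~Wrochna, and S.~\v{Z}ivn\'y. The power of the combined basic linear programming and affine relaxation for promise constraint satisfaction problems. \emph{SIAM J. Comput.} 49, 2020.
\bibitem[BMV25]{BMV25} A.~Bortolotti, M.~Mastrolilli, and L.~F.~Vargas. On the degree automatability of sum-of-squares proofs. \emph{ICALP}, 2025.
\bibitem[BR22]{BR22} A.~Bulatov and A.~Rafiey. On the complexity of CSP-based ideal membership problems. \emph{STOC}, 2022.
\bibitem[CFLP00]{CFLP00} R.~Carr, L.~Fleischer, V.~Leung, and C.~Phillips. Strengthening integrality gaps for capacitated network design and covering problems. \emph{SODA}, 2000.
\bibitem[C\v{Z}23]{CZ23} L.~Ciardo and S.~\v{Z}ivn\'y. Hierarchies of minion tests for PCSPs through tensors. \emph{SODA}, 2023.
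\bibitem[C\v{Z}24]{CZ24} L.~Ciardo and S.~\v{Z}ivn\'y. Semidefinite programming and linear equations vs.\ homomorphism problems. \emph{STOC}, 2024.
\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem[GPS23]{GPS23} S.~Gribling, S.~Polak, and L.~Slot. A note on the computational complexity of the moment-SOS hierarchy for polynomial optimization. \emph{ISSAC}, 2023.
\bibitem[Gri01]{Gri01} D.~Grigoriev. Complexity of Positivstellensatz proofs for the knapsack. \emph{Computational Complexity} 10, 2001.
\bibitem[Hak20]{Hak20} T.~Hakoniemi. Feasible interpolation for polynomial calculus and sums-of-squares. \emph{ICALP}, 2020.
\bibitem[Hak21]{Hak21} T.~Hakoniemi. Monomial size vs.\ bit-complexity in sums-of-squares and polynomial calculus. \emph{LICS}, 2021.
\bibitem[Jia22]{Jia22} H.~Jiang. Minimizing convex functions with rational minimizers. \emph{J. ACM} 70, 2022.
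\bibitem[Lar25]{Lar25} A.~Larrauri. Ineffectiveness for search and undecidability of PCSP meta-problems. arXiv:2504.04639, 2025.
\bibitem[Las01]{Las01} J.~B.~Lasserre. Global optimization with polynomials and the problem of moments. \emph{SIAM J. Optim.} 11, 2001.
\bibitem[Len83]{Len83} H.~W.~Lenstra, Jr. Integer programming with a fixed number of variables. \emph{Math. Oper. Res.} 8, 1983.
\bibitem[LLL82]{LLL82} A.~K.~Lenstra, H.~W.~Lenstra, Jr., and L.~Lov\'asz. Factoring polynomials with rational coefficients. \emph{Math. Ann.} 261, 1982.
\bibitem[Mas21]{Mas21} M.~Mastrolilli. The complexity of the ideal membership problem for constrained problems over the Boolean domain. \emph{ACM Trans. Algorithms} 17, 2021.
\bibitem[O'D17]{OD17} R.~O'Donnell. SOS is not obviously automatizable, even approximately. \emph{ITCS}, 2017.
\bibitem[Par00]{Par00} P.~Parrilo. \emph{Structured semidefinite programs and semialgebraic geometry methods in robustness and optimization}. PhD thesis, Caltech, 2000.
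\bibitem[PK97]{PK97} L.~Porkolab and L.~Khachiyan. On the complexity of semidefinite programs. \emph{J. Global Optim.} 10, 1997.
\bibitem[RW17]{RW17} P.~Raghavendra and B.~Weitz. On the bit complexity of sum-of-squares proofs. \emph{ICALP}, 2017.
\bibitem[TV08]{TV08} S.~Tarasov and M.~Vyalyi. Semidefinite programming and arithmetic circuit evaluation. \emph{Discrete Appl. Math.} 156, 2008.
\end{thebibliography}
\end{document}
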